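\documentclass{article}
\usepackage{amsmath,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\def\C{\mathbb C}\def\R{\mathbb R}\def\H{\mathbb H}\def\E{\mathbb E}
\def\K{\mathcal K}\def\P{\mathcal P}\def\I{\mathcal I}
\def\T{\mathcal T}\def\X{\mathcal X}
\def\n{\mathbf n}\def\e{\mathbf e}\def\1{\mathbf 1}\def\d{\mathrm d}
\def\Ad{\mathrm{Ad}\,}\def\Re{\mathrm{Re}\,}\def\Im{\mathrm{Im}\,}
\def\wt{\widetilde}\def\pa{\partial}
\def\Pf{\noindent{\bf Proof.} }
\def\QED{\hfill$\blacksquare$\par\vskip4pt}

\begin{document}

\begin{center}
{\Large\bf The random wave field of focusing NLS\\[2pt] soliton gases and condensates}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
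\end{center}

\begin{abstract}
A soliton gas for the focusing nonlinear Schr\"odinger equation (fNLS) is meant to be the large genus limit of finite-gap solutions with random phases. We prove that this limit exists as a stationary random solution, both for gases with exponentially small bands and for condensates on an arbitrary poly-continuum $\K$, and that it does not depend on the fine arrangement of the branch points. The proof rests on a rigidity theorem, which recovers an ergodic invariant measure of the fNLS hierarchy from its mean densities and fluxes.

When $\K$ is a union of trees rooted on $\R$ we solve the condensate exactly. Its whole space-time field is obtained from a three-dimensional Brownian motion, coupled to the Loewner chain of $\K$ and run for a time equal to the Dirichlet energy of $\K$. For a vertical segment, which models the final state of modulational instability, we deduce that the field is mixing in space and time, that the mass of a long interval has Gaussian fluctuations of order one, and that the power spectrum has a density which is not $o(|k|^{-1/2})$ at zero wavenumber.
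\end{abstract}

\tableofcontents

\section{Introduction}

Let $E$ be a set of $N$ distinct points of the upper half-plane $\H$. The finite-gap solutions of
\begin{equation}\label{nls}
i\psi_t+\psi_{xx}+2|\psi|^2\psi=0
\end{equation}
whose spectral curve is branched at $E\cup\bar E$ fill an $N$-dimensional torus. Choosing the phases independently and uniformly gives a stationary random solution $\psi_E$. In the spectral theory of \cite{El,ET}, a {\it soliton gas} is what becomes of $\psi_E$ when $N\to\infty$ and $E$ accumulates on a compact set $\K$. This {\it thermodynamic limit} is described through the nonlinear dispersion relations (NDR), the first of which reads
\begin{equation}\label{ndr}
\int_\K G(z,z')u(z')\,\d\varphi(z')+\nu(z)u(z)=\Im z,\qquad G(z,z')=\ln\left|\frac{z-\bar z'}{z-z'}\right|.
\end{equation}
Here $\varphi$ is the limiting distribution of the bands and $\nu\ge0$ is the exponential rate at which they shrink. A {\it soliton condensate} is the case $\nu\equiv0$.

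Bertola and Tovbis \cite{BT} studied condensates on a {\it poly-continuum} $\K\subset\overline\H$, that is, a finite union of compact connected sets with more than one point each. Let $g$ be the bounded continuous function on $\overline\H$ that is harmonic off $\K$ and equals $\Im z$ on $\K\cup\R$. The Dirichlet energy $\I(\K)$ and the quasimomentum $\P$ satisfy, with the last two relations holding near infinity,
\begin{equation}\label{quasi}
\I(\K)=\frac1\pi\iint_\H|\nabla g|^2,\qquad \Im\P=\Im z-g,\qquad \P(z)=z+\frac{\I(\K)}z+O(z^{-2}).
\end{equation}
They identify $2\I(\K)$ with the average intensity of the condensate and minimize it. They also name the larger goal, which is to find the limiting statistics of $\psi_E$. They leave open whether a limiting wave field exists, and note that for condensates even the derivation of the NDR was unfinished.

In this paper we construct the limiting field, compute it for condensates attached to $\R$, and determine its large scale behaviour in the main example. The results are stated in Subsection \ref{results}. Their background is discussed in Subsection \ref{background}.

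\subsection{Description of the results}\label{results}

\paragraph{Existence of the thermodynamic limit.}

\begin{definition}\label{thermo}
A sequence of finite sets $E_n\subset\H$ is {\rm thermodynamic} in either of the following cases.
\begin{itemize}
\item[\rm(C)] {\rm Condensate on a poly-continuum $\K\subset\overline\H$.} Let $\varepsilon_n$ be the Hausdorff distance between $E_n$ and $\K$, and let $d_n$ be the least distance between two points of $E_n\cup\bar E_n$. We require $\varepsilon_n\to0$ and $\varepsilon_n\ln d_n\to0$. Each component of $\K$ disjoint from $\R$ must have an even number of points of $E_n$ within distance $\varepsilon_n$.
\item[\rm(G)] {\rm Gas with data $(\varphi,\nu)$.} Here $E_n=\{a_j\pm\delta_j\}_{j=1}^n$, where $a_j$ and $\delta_j\in\C$ depend on $n$ and the $a_j$ lie in a fixed compact $\K\subset\H$. The empirical distribution of the $a_j$ converges to $\varphi$, and any disk of radius $r$ contains at most $1+Cnr$ of them. Finally $\max_j|n^{-1}\ln|\delta_j|+\nu(a_j)|\to0$, where $\nu>0$ is continuous on $\K$.
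\end{itemize}
\end{definition}

\begin{theorem}\label{thmA}
Along a thermodynamic sequence, $\psi_{E_n}$ converges in law in $C^\infty(\R^2)$. The limit is a random global solution of \eqref{nls}, and its law is invariant under translations in $(x,t)$ and under phase rotations. In case {\rm(G)} this law depends only on $(\varphi,\nu)$. In case {\rm(C)} it depends only on $\K$, and the limit $\psi_\K$ satisfies $\E|\psi_\K|^2=2\I(\K)$.
\end{theorem}

\paragraph{Exact solution of the condensate.}
For a bounded piecewise continuous $W:[0,T]\to\R$ consider the reverse Loewner flow
\begin{equation}\label{loewner}
\pa_rf_r(\zeta)=-\frac1{f_r(\zeta)-W_r},\qquad f_0(\zeta)=\zeta .
\end{equation}
The maps $f_r$ are conformal off a compact interval $\Sigma\subset\R$. We say that $W$ {\it generates} $\K$ if $f_T(\H)$ is the unbounded component of $\H\setminus\K$. Then $f_T=\P^{-1}$ and $T=\I(\K)$. By Loewner's theorem \cite[Ch.~4]{Law}, applied to one arc after another, every finite disjoint union of trees made of finitely many smooth arcs and rooted on $\R$ is generated in this way. This includes the minimizers of maximal connectivity in \cite{BT}.

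For $X\in\C^3$ put $\hat X=-\frac i2\sum_aX^a\sigma_a$, where $\sigma_a$ are the Pauli matrices. Let $B$ be a standard Brownian motion in $\R^3$, and define $M_r(\zeta)\in SL_2(\C)$ by the Stratonovich equation
\begin{equation}\label{sde}
\d M_r(\zeta)=\frac{\circ\,\d\hat B_r}{f_r(\zeta)-W_r}\,M_r(\zeta),\qquad M_0=\1 .
\end{equation}

\begin{theorem}\label{thmB}
Let $W$ generate the poly-continuum $\K$. For each $(x,t)$ there is a unique matrix function $M^{x,t}(\zeta)=\1+\hat{\mathbf B}(x,t)\zeta^{-1}+\dots$, analytic off $\Sigma$, such that
\[
M^{x,t}(\zeta)\,e^{-i(x\zeta+2t(\zeta^2-2T))\sigma_3}\,M_T(\zeta)^{-1}
\]
is an entire function of $z=f_T(\zeta)$. The $\R^3$-valued field $\mathbf B$ is stationary, $\mathbf B(0,0)=B_T$, and
\[
\psi=\mathbf B^2+i\mathbf B^1\quad\text{has the law of }\psi_\K,\qquad\qquad \pa_x\mathbf B^3=|\psi|^2-2\I(\K).
\]
\end{theorem}

The energy minimized in \cite{BT} is thus the duration of a Brownian motion. All derivatives of $\psi$ at the origin are iterated It\^o integrals. For example, with $b=B^2+iB^1$, the expansion \eqref{jets} below gives
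\[
\psi(0,0)=b_T,\qquad \psi_x(0,0)=-2i\int_0^TW_r\,\d b_r-2\int_0^Tb_r\,\d B^3_r .
\]
So the field is Gaussian at each point without being a Gaussian field. It is also {\it hyperuniform}: the variance of $\int_0^\ell|\psi_\K|^2\d x$ is at most $4\I(\K)$ for every $\ell$.

\paragraph{The bound state condensate.}
This is the case $\K=[0,i]$. Other vertical segments reduce to it by scaling and a Galilean boost.

\begin{theorem}\label{thmC}
Let $\psi=\psi_{[0,i]}$.
\begin{itemize}
\item[\rm(i)] The field is mixing: for all square integrable functionals $F,F'$, the covariance of $F(\psi(\cdot+x,\cdot+t))$ and $F'(\psi)$ tends to $0$ as $|x|+|t|\to\infty$.
\item[\rm(ii)] As $\ell\to\infty$, the integral $\int_0^\ell(|\psi|^2-1)\,\d x$ converges in law, without normalization, to a standard Gaussian.
\item[\rm(iii)] There is a probability density $S$ with $\E\,\psi(x,t)\overline{\psi(0,t)}=\int e^{ikx}S(k)\,\d k$, and
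\[
\limsup_{k\downarrow0}\,k^{-1/2}\int_{-k}^kS(k')\,\d k'>0 .
\]
\end{itemize}
\end{theorem}

We do not prove a matching upper bound in (iii), mixing for other supports, or the relaxation of a perturbed plane wave to $\psi_{[0,i]}$.

\subsection{Motivation and earlier work}\label{background}

The NDR were solved in \cite{KT}. For $\nu>0$ they were derived in \cite{TW}, together with the limits of the averaged conserved quantities. These results concern averages and do not produce a field. Limits of $N$-soliton solutions such as those of \cite{GGMN,GMM} concern the field itself, but they are deterministic at leading order.

What is known about the random field comes mainly from simulations. Agafontsev and Zakharov \cite{AZ} found that a plane wave perturbed by small noise approaches a stationary state with Gaussian one-point statistics. In this state the spectral peak at $k=0$ is replaced by a power singularity, with fitted exponent close to $2/3$ for the smallest $k$ and close to $1/2$ in a second range. Gelash et al.\ \cite{Gel} identified this state numerically with the bound state condensate. Taking its one-point law as input, Congy and El \cite{CE} obtained intensity distributions for other bound state gases, and they name correlation functions and power spectra as the next problem. For KdV with white noise data, mixing was recently proved in \cite{Mix}.

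Several of our tools have precedents. That averaged fluxes are normalized Abelian differentials goes back to \cite{FFM}. A determinantal description of averaged KdV fields was proposed in \cite{BBS} and studied, under a conjecture, in \cite{Nak}. Theorem \ref{rigid} is a statement of this kind for fNLS, proved by a different method. The $2\times2$ case of \eqref{fact} is the factorization of \cite{Zam}, and the determinants in Lemma \ref{lower} are familiar from uniform spanning trees \cite{KKP}. The coupling of Loewner's equation to a Brownian motion in $\mathfrak{su}(2)$ was introduced, with Brownian $W$, in \cite{BGLW} for the Wess--Zumino--Witten model. Invariant and unitarizing measures for loop groups are constructed in \cite{Pic,Bav}. To our knowledge these last constructions have not been connected with fNLS before.

\section{Zakharov--Shabat flows and their invariant measures}

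We have $[\hat X,\hat Y]=\widehat{X\times Y}$, and for $g\in SL_2(\C)$ we define $\Ad g$ on $\C^3$ by $\widehat{\Ad g\,X}=g\hat Xg^{-1}$. The dot product is bilinear. The standard bases of $\R^3$ and $\C^2$ are $\e_a$ and $v_a$. An analytic $SL_2$-valued function is {\it unitary} if $g(\bar z)^*g(z)=\1$. A scalar or vector function is {\it real} if it is real on $\R$.

The phase space $\X_R$ consists of the real analytic maps $\n:\{R<|z|\le\infty\}\to\C^3$ with $\n\cdot\n=1$ and $\n(\infty)=\e_3$, with locally uniform convergence. For real $z$, $\n(z)$ lies on the unit sphere.

Let $\theta$ be real and analytic near $\{|z|\le R\}$. By Lemma \ref{birk} there are unique unitary functions $\Phi$, analytic near $\{|z|\le R\}$, and $k$, analytic in $|z|>R$ with $k(\infty)=\1$, such that
\begin{equation}\label{flow}
\Phi=k\,e^{\theta\hat\n}.\qquad\text{We set}\quad \T_\theta\n=\Ad\Phi\,\n=\Ad k\,\n\in\X_R .
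\end{equation}
Uniqueness gives $\T_\theta\T_{\theta'}=\T_{\theta+\theta'}$. Differentiating \eqref{flow} along $\n_s=\T_{s\theta}\n$ gives
\begin{equation}\label{lax}
\pa_s\Phi\,\Phi^{-1}=(\theta\hat\n_s)_+,\qquad \pa_s\n_s=(\theta\n_s)_+\times\n_s,
\end{equation}
where $(\cdot)_+$ is the part of the Laurent series with nonnegative powers. A constant $\theta$ gives a rotation about $\e_3$.

\paragraph{Space and time.}
Take $\theta=2xz+4tz^2$, write $\T_\theta\n=\e_3+\sum_j\n_jz^{-j}$, and put $q_j=n_j^1-in_j^2$ and $\psi=q_1$. Then $\Phi$ is entire and solves the Zakharov--Shabat equation
\begin{equation}\label{zs}
i\pa_x\Phi=\begin{pmatrix}z&\psi\\ \bar\psi&-z\end{pmatrix}\Phi .
\end{equation}
The relation $\n\cdot\n=1$ and the $x$-equation in \eqref{lax} give
\begin{equation}\label{jets}
n_1^3=0,\qquad n_2^3=-\tfrac12|\psi|^2,\qquad q_2=\tfrac i2\psi_x,\qquad q_3=-\tfrac14(\psi_{xx}+2|\psi|^2\psi).
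\end{equation}
The $t$-equation gives $i\psi_t=4q_3$, which is \eqref{nls}. By Lemma \ref{birk}, the map $\n\mapsto\psi$ is continuous from $\X_R$ to $C^\infty(\R^2)$.

\paragraph{Conservation laws.}
For real $w$ with $|w|>R$ let $D_w$ be the generator of the flow with $\theta=(z-w)^{-1}$. In this case $(\theta\n)_+=\n(w)/(z-w)$, so that
\begin{equation}\label{Dw}
D_w\n(z)=\frac{\n(w)\times\n(z)}{z-w}.\qquad\text{We put}\quad J(z,w)=\frac{\n(z)\cdot\n(w)}{(z-w)^2}.
\end{equation}
The expression
\begin{equation}\label{cons}
D_uJ(z,w)=\frac{\det(\n(u),\n(z),\n(w))}{(u-z)(z-w)(w-u)}
\end{equation}
is symmetric in $u,z,w$. Thus $J$ generates the densities and fluxes of the conservation laws of the hierarchy.

We need one more identity. Let $\xi(z)$ and $\eta(z)$ be right and left eigenvectors of $\n(z)\cdot\sigma$ with eigenvalue $1$ and $\eta\xi=1$. Transport them along $D_w$ by $\xi_s=\Phi\xi$ and $\eta_s=\eta\Phi^{-1}$. Since $\eta(X\cdot\sigma)\xi=X\cdot\n(z)$, \eqref{lax} gives
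\begin{equation}\label{berry}
\pa_s(\eta_s\,\d_z\xi_s)=\tfrac i2\,J(z,w)\big|_{\n_s}\,\d z .
\end{equation}

\begin{definition}
A {\rm state} is a probability measure on some $\X_R$ that is invariant under all $\T_\theta$. Its {\rm kernel} is $\bar J(z,w)=\E J(z,w)$, for real $z\ne w$. The state is {\rm self-averaging} if the time average of each $J(z,w)$ along the flow $D_w$ converges in probability to a constant. It is {\rm factorized} if, for all distinct real $z_1,\dots,z_k,w_1,\dots,w_k$ of modulus greater than $R$,
\begin{equation}\label{fact}
\E\det[J(z_i,w_j)]=\det[\bar J(z_i,w_j)].
\end{equation}
\end{definition}

\begin{lemma}\label{null}
A state that is ergodic for the group $\{\T_\theta\}$ is self-averaging. A self-averaging state is factorized.
\end{lemma}
\Pf The time average of $J(z,w)$ along $D_w$ exists by the ergodic theorem. By \eqref{cons}, $D_uJ(z,w)$ is the $D_w$-derivative of the bounded function $J(z,u)$, so the average is invariant under $D_u$ for all real $u\neq z,w$. Real combinations of the functions $(z-u)^{-1}$ approximate every $\theta$, and the first claim follows.

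Now let $s\in\R^k$ be the times of the flows $D_{z_1},\dots,D_{z_k}$. By \eqref{cons} there is a Lipschitz map $y:\R^k\to\R^k$ with $y(0)=0$ and $\pa y_j/\pa s_i=J(z_i,w_j)|_{\n_s}$. The maps $y^L(s)=y(Ls)/L$ have a common deterministic Lipschitz constant. Moving along one coordinate at a time and using stationarity, we see that they converge in probability, locally uniformly, to the linear map with matrix $[\bar J(z_i,w_j)]$. Jacobians of uniformly Lipschitz maps converge weakly when the maps converge uniformly \cite{Dac}. Hence $\E\int_{[0,1]^k}\det\nabla y^L$ tends to the right side of \eqref{fact}. By stationarity it equals the left side for every $L$.\QED

\subsection{Finite-gap tori}

Let $E\subset\H\cap\{|z|<R\}$ have $N$ points and let $P_E=\prod_{e\in E}(z-e)(z-\bar e)$. Consider the maps $\n=\mathbf L/\sqrt{P_E}\in\X_R$, where $\mathbf L=z^N\e_3+\dots$ is a real vector polynomial with $\mathbf L\cdot\mathbf L=P_E$. We use the classical fact \cite{Pre,BBEIM} that these maps form an $N$-torus on which the $\T_\theta$ act transitively by translations, and that the corresponding $\psi$ are the finite-gap solutions branched at $E\cup\bar E$. Haar measure on this torus is therefore an ergodic state, and it produces $\psi_E$. Denote its kernel by $\bar J_E$, and put
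\[
p_w(z)=\frac{\Im z}{|z-w|^2}.
\]

\begin{proposition}\label{torus}
For real $w$ with $|w|>R$, the function $V(z)=\Im\int_\infty^z\bar J_E(z',w)\,\d z'$ continues to a harmonic function on the double cover of $\H$ branched at $E$. It is odd under the exchange of sheets and satisfies $|V|\le p_w$. On the initial sheet, $V-p_w$ is harmonic in $R<|z|\le\infty$ and odd under conjugation.
\end{proposition}
\Pf The form $\bar J_E\,\d z$ is an odd meromorphic differential on the curve $y^2=P_E(z)$, and it is real over $\R$. Its only poles lie over $w$, with principal parts $\pm(z-w)^{-2}\d z$, because $\n\cdot\n'=0$.

Take a closed path on the curve avoiding the branch points and the points over $w$ and $\infty$. Choose smooth eigenvectors $\xi,\eta$ along it and set $H=\Re\oint\eta\,\d\xi$. Another choice changes the integral by an element of $2\pi i\mathbb Z$, so $H$ is a smooth function on the torus. By \eqref{berry}, $D_wH=-\frac12\Im\oint J\,\d z$. Since $\E D_wH=0$, all periods of $\bar J_E\,\d z$ are real, and $V$ is single-valued on the curve.

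The integral of $\bar J_E\,\d z$ from $\bar e$ to $e\in E$ along a symmetric path equals $2iV(e)$. It is also half of a period, so $V(e)=0$. Hence $V$ is odd, and it vanishes over $\R\setminus\{w\}$. The function $|V|-p_w$ is then bounded and subharmonic in $\H$, with zero boundary values, so it is nonpositive.\QED

\section{Loewner chains and Brownian motion}

Let $f_r$ and $M_r$ be as in \eqref{loewner} and \eqref{sde}. The function $M_r$ is unitary and analytic off $\Sigma$, with $M_r(\infty)=\1$. Let $\gamma$ be unitary and analytic near $\Sigma$, and let $\Gamma$ be a symmetric curve closely surrounding $\Sigma$. Lemma \ref{birk} on the curve $f_r(\Gamma)$ gives a unique unitary $h_r$, analytic inside $f_r(\Gamma)$, such that
\begin{equation}\label{dress}
\wt M_r(\zeta)=h_r(f_r(\zeta))\,M_r(\zeta)\,\gamma(\zeta)^{-1}
\end{equation}
is analytic outside $\Gamma$ and equals $\1$ at infinity. This {\it dressing} is a group action. The next proposition shows that it only rotates the noise.

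\begin{proposition}\label{inv}
The process $\wt M_r$ solves \eqref{sde} with $B$ replaced by the standard Brownian motion $\wt B=\int\Ad h_r(W_r)\,\d B_r$ (It\^o integral). In particular, $\wt M$ and $M$ have the same law.
\end{proposition}
\Pf For $r$ in a short interval we can factorize on a fixed curve of the $z$-plane. The factors are smooth functions of an It\^o process with values in $H^1$ of that curve. By It\^o's formula in Hilbert space \cite{DZ}, $h_r$ and $\wt M_r$ are It\^o processes whose coefficients are analytic inside and outside, respectively.

For an $SL_2$-valued It\^o process $g$, let $\widehat{\delta g}$ be the traceless part of the It\^o differential $\d g\,g^{-1}$. It equals $\circ\,\d g\,g^{-1}$, because the square of a traceless matrix is scalar. The product rule reads
\[
\delta(hg)=\delta h+\Ad h\,\delta g+\tfrac12\,\delta h\times\Ad h\,\delta g .
\]
Put $z=f_r(\zeta)$, $O=\Ad h_r$ and $\hat A=\pa_zh_r\,h_r^{-1}$. From \eqref{loewner}, \eqref{sde} and \eqref{dress},
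\begin{equation}\label{key}
\delta\wt M=\delta h(z)+\frac{O(z)\,\d B-A(z)\,\d r+\frac12\,\delta h(z)\times O(z)\,\d B}{z-W_r}.
\end{equation}
The left side is analytic outside the curve and vanishes at infinity. The right side is analytic inside, except for a simple pole at $W_r$. By Liouville's theorem, both sides equal the principal part at this pole.

Comparing martingale parts, we find that the martingale part of $\delta h(z)$ is $-\frac{O(z)-O(W_r)}{z-W_r}\,\d B$. At $z=W_r$ this is $-A\times\d\wt B$, with $A=A(W_r)$. Since $W_r$ is real, $O(W_r)\in SO(3)$, and $\wt B$ is a Brownian motion by L\'evy's theorem. The drift of the residue in \eqref{key} is therefore
\[
-A-\tfrac12\sum_a(A\times\e_a)\times\e_a=-A+A=0 .
\]
Thus $\delta\wt M=\d\wt B/(f_r-W_r)$. Finally $\wt M_0=\1$, because $h_0=\gamma$.\QED

Put $m=M_T\circ\P$, $\wt m=\wt M_T\circ\P$ and $\n=\Ad m\,\e_3$. Fix $R$ such that $\P$ maps $|z|>R$ into the complement of $\Sigma$. Then $\n\in\X_R$.

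\begin{corollary}\label{brown}
The law of $\n$ is a self-averaging state with kernel
\begin{equation}\label{kernelP}
\bar J(z,w)=\frac{\P'(z)\P'(w)}{(\P(z)-\P(w))^2}.
\end{equation}
\end{corollary}
\Pf Given $\theta$, let $\vartheta$ be the inner Cauchy integral of $\theta\circ f_T$. Then $\vartheta\circ\P-\theta$ extends analytically to $|z|>R$ and vanishes at infinity. Dressing by $\gamma=e^{\vartheta\hat\e_3}$ gives
\begin{equation}\label{bloch}
h_T=\wt m\,e^{\vartheta(\P)\hat\e_3}\,m^{-1}=\big(\wt m\,m^{-1}e^{(\vartheta(\P)-\theta)\hat\n}\big)e^{\theta\hat\n}.
\end{equation}
By uniqueness in \eqref{flow}, $h_T=\Phi$ and $\T_\theta\n=\Ad\wt m\,\e_3$. Invariance now follows from Proposition \ref{inv}. The pairs that we shall use are
\begin{equation}\label{pairs}
\theta=2xz+4tz^2,\quad\vartheta=2x\zeta+4t(\zeta^2-2T);\qquad\quad
\theta=\frac1{z-w},\quad\vartheta=\vartheta_w=\frac{\P'(w)}{\zeta-\P(w)} .
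\end{equation}
Apply \eqref{berry} with $\xi=mv_1$, so that $\xi_s=e^{-is\vartheta_w(\P)/2}\,\wt m\,v_1$. With $\bar J$ denoting the right side of \eqref{kernelP}, we get
\[
\frac i2\int_0^s\big(J(z,w)|_{\n_{s'}}-\bar J(z,w)\big)\,\d s'=(\wt m^{-1}\wt m')_{11}(z)-(m^{-1}m')_{11}(z).
\]
The law of each term on the right does not depend on $s$. Dividing by $s$ and letting $s\to\infty$ proves the claim.\QED

\section{Rigidity of factorized states}

Let $C(z_1,\dots,z_n)$ be the projection of $\E\,\n(z_1)\otimes\dots\otimes\n(z_n)$ onto the $SO(3)$-invariant tensors.

\begin{theorem}\label{rigid}
There are tensor-valued rational functions $A_I$, independent of the state, such that every factorized state satisfies, at generic real points,
\[
C(z_1,\dots,z_n)=\sum_{I\subset\{1,\dots,n\},\ |I|=n/2}A_I(z_1,\dots,z_n)\,\det[\bar J(z_i,z_j)]_{i\in I,\,j\notin I}.
\]
(For odd $n$ the sum is empty.) Two factorized states with the same kernel coincide. In particular, an ergodic state is determined by its kernel.
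\end{theorem}

The proof is preceded by two lemmas. Let $\kappa_{ij}$ be the linear map that deletes the factor $X_i$ from $X_1\otimes\dots\otimes X_n$ and replaces $X_j$ by $X_i\times X_j$. For any state, $\E D_{z_i}\bigotimes_{j\ne i}\n(z_j)=0$. By \eqref{Dw} and the $SO(3)$-equivariance of $\kappa_{ij}$,
\begin{equation}\label{ward}
\sum_{j\ne i}\frac{\kappa_{ij}C}{z_j-z_i}=0,\qquad i=1,\dots,n .
\end{equation}
Let $\mathcal N_z$ be the space of invariant tensors that solve \eqref{ward}. Let $c_n$ be the number of nonnegative paths of length $n$ from $0$ to $0$ with steps $\pm1$. It is also the number of noncrossing perfect matchings of $\{1,\dots,n\}$.

\begin{lemma}\label{upper}
For $z$ outside a proper algebraic set, $\dim\mathcal N_z\le c_n$.
\end{lemma}
\Pf Take $z_j=\Lambda^j$, multiply the $i$-th equation by $-z_i$, and let $\Lambda\to\infty$. The rank of a linear system is lower semicontinuous, so it suffices to count the solutions of $\sum_{j<i}\kappa_{ij}C=0$, $i=1,\dots,n$.

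Decompose $(\C^3)^{\otimes n}$ according to the spins $s_1,\dots,s_n$ of the products of the first $1,\dots,n$ factors. The invariant tensors have a basis indexed by sequences with $s_0=s_n=0$ and $|s_i-s_{i-1}|\le1$ that obey the Clebsch--Gordan rule. The map $\sum_{j<i}\kappa_{ij}$ is the action of the $i$-th factor, viewed as the Lie algebra, on the preceding factors. By Schur's lemma it kills the components with $s_i=s_{i-1}\pm1$. It is injective on the sum of those with $s_i=s_{i-1}$, which occur only for $s_{i-1}\ge1$. The common kernel is therefore spanned by the $c_n$ paths with steps $\pm1$.\QED

For even $n$ and $|I|=n/2$, define a linear functional by
\[
\Delta_I(X_1\otimes\dots\otimes X_n)=\det\left[\frac{X_i\cdot X_j}{(z_i-z_j)^2}\right]_{i\in I,\,j\notin I}.
\]

\begin{lemma}\label{lower}
For distinct nonzero real $z_i$, the map $(\Delta_I)_I$ has rank at least $c_n$ on $\mathcal N_z$.
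\end{lemma}
\Pf We test it on the states of Corollary \ref{brown}, with $R<\min|z_i|$. They are factorized by Lemma \ref{null}. Hence the image contains the vector $(F_I(\zeta))_I$, where
\[
F_I(\zeta)=\det[(\zeta_i-\zeta_j)^{-2}]_{i\in I,\,j\notin I},\qquad \zeta_i=\P(z_i).
\]
Let $W$ take $n$ distinct values $u_l\in(-R,R)$ during short times $\epsilon_l$. Then $\pa\zeta_i/\pa\epsilon_l=(z_i-u_l)^{-1}$ at $\epsilon=0$, which is an invertible Cauchy matrix. So the attainable $\zeta$ fill an open set, and it suffices to find $c_n$ linearly independent rational functions among the $F_I$.

For a perfect matching $\pi$ put $m_\pi=\prod_{\{i,j\}\in\pi}(\zeta_i-\zeta_j)^{-2}$. These functions are linearly independent, as one sees by dividing a relation by $m_\pi$ and letting the pairs of $\pi$ collide at distinct points. Each $F_I$ is a signed sum of the $m_\pi$ whose pairs all join $I$ to its complement. Let $I(\pi)$ be the set of left ends of the pairs of $\pi$. If $m_\pi$ occurs in $F_I$, then $\sum_{i\in I(\pi)}i\le\sum_{i\in I}i$, with equality only if $I(\pi)=I$. A noncrossing $\pi$ is determined by $I(\pi)$. Therefore, for noncrossing $\pi$ and $\pi'$, the coefficients of $m_{\pi'}$ in $F_{I(\pi)}$ form a triangular matrix with diagonal entries $\pm1$.\QED

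\paragraph{Proof of Theorem \ref{rigid}.}
For odd $n$ we have $c_n=0$. For even $n$ the two lemmas show that $(\Delta_I)_I$ is injective on $\mathcal N_z$ for generic $z$. Thus $C$ is the unique solution of the linear system formed by \eqref{ward} and the equations $\Delta_IC=\det[\bar J(z_i,z_j)]_{i\in I,j\notin I}$. Cramer's rule gives the formula.

By continuity, the kernel determines $C$ at all real points, including coinciding ones. These tensors are the moments of the bounded vectors $O\n(z)$, where $O$ is an independent uniform rotation. Hence they determine the law of the analytic function $O\n$. The state is invariant under rotations about $\e_3$, so it is recovered by applying to $O\n$ a uniform rotation among those sending $O\n(\infty)$ to $\e_3$.\QED

\section{The thermodynamic limit}

Let $E_n\subset\{|z|<R\}$ be thermodynamic, with $\K$ in the same disk. Fix a real $w$ with $|w|>R$, and let $V_n$ be the function of Proposition \ref{torus} for $E_n$. In $|z|>R$ we have $\bar J_{E_n}(z,w)=2i\pa_zV_n(z)$, so it suffices to find the limit of $V_n$ in order to find the limit of the kernels.

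\begin{proposition}\label{limC}
In case {\rm(C)}, $V_n\to V_w$ locally uniformly in the unbounded component $\Omega$ of $\H\setminus\K$. Here $p_w-V_w$ is the bounded harmonic function in $\Omega$ with boundary values $p_w$ on $\K$ and $0$ on $\R$.
\end{proposition}
\Pf By the parity assumption, $V_n$ has a single-valued branch on any connected compact subset of $\Omega$ for large $n$. By Proposition \ref{torus} and the maximum principle near $w$, the functions $p_w-V_n$ are uniformly bounded, and their subsequential limits vanish on $\R$. It remains to show that every limit of $V_n$ tends to zero at each $z_0\in\K\cap\H$.

The function $V_n$ changes sign after one turn around $e\in E_n$. So its zero set meets every circle about $e$ of radius at most $d_n/4$. By circular projection, the part $Z_e$ of the zero set in $\{|z-e|\le d_n/4\}$ has capacity at least $d_n/16$.

Fix a small $r$ and let $n$ be large. Since $\K$ contains a continuum through $z_0$, we have $d_n\le2\varepsilon_n$, and there are $q=\lfloor r/(8\varepsilon_n)\rfloor$ points $e_j\in E_n$ with $\big||e_j-z_0|-6j\varepsilon_n\big|\le\varepsilon_n$. The sets $Z_{e_j}$ and $Z_{e_l}$ are at distance at least $|j-l|\varepsilon_n$. The average of their equilibrium measures has logarithmic energy at most
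\[
\frac1q\ln\frac{16}{d_n}+\frac1{q^2}\sum_{j\ne l}\ln\frac1{|j-l|\varepsilon_n}\le\ln\frac1r+C,
\]
with an absolute constant $C$, because $\varepsilon_n\ln d_n\to0$. Thus the subharmonic function $|V_n|$ vanishes on a subset of $\{|z-z_0|\le r\}$ of capacity at least $e^{-C}r$. Comparison with the Green potential, in the disk of radius $4r$, of the equilibrium measure of this set gives
\[
\max_{|z-z_0|\le r}|V_n|\le(1-c)\max_{|z-z_0|\le4r}|V_n|
\]
with an absolute $c>0$. Iterating, $\limsup_n\max_{|z-z_0|\le r}|V_n|\to0$ as $r\to0$.\QED

\begin{proposition}\label{limG}
In case {\rm(G)}, $V_n\to V_w=p_w-\int G(\cdot,z')u(z')\,\d\varphi(z')$ in $|z|>R$. Here $u\in L^2(\varphi)$ is the unique solution of \eqref{ndr} with right side $p_w$.
\end{proposition}
\Pf Cut along the segments $[a_j-\delta_j,a_j+\delta_j]$, and define $\xi_j(z)$ by $z=a_j+\frac12\delta_j(\xi_j+\xi_j^{-1})$, with $|\xi_j|\ge1$ on the initial sheet. The $a_j$ are separated by $c/n$. Hence $V_n$ is bounded and harmonic in $\varrho^{-1}\le|\xi_j|\le\varrho$, where $\varrho=e^{c'n}$, and it is odd under $\xi_j\mapsto\xi_j^{-1}$. Therefore
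\[
V_n=\frac{u_j}n\ln|\xi_j|+\Re\sum_{l\ge1}\alpha_{jl}(\xi_j^l-\xi_j^{-l}),\qquad |u_j|\le C,\quad|\alpha_{jl}|\le C\varrho^{-l}.
\]
Since $\xi_j^l+\xi_j^{-l}$ is a polynomial in $z$, the function
\[
V_n-p_w+\frac1n\sum_ju_j\ln\left|\frac{\xi_j(\bar z)}{\xi_j(z)}\right|+2\,\Re\sum_{j,l}\alpha_{jl}\xi_j^{-l}
\]
is bounded and harmonic in $\H$. It is $O(n/\varrho)$ on $\R$, hence everywhere, and so is its last term. Evaluating at the branch point $a_i+\delta_i$, where $V_n=0$, we get
\[
\frac1n\sum_{j\ne i}G(a_i,a_j)u_j+\nu(a_i)u_i=p_w(a_i)+o(1)
\]
uniformly in $i$. By the counting assumption, the terms with $|a_i-a_j|<\epsilon$ contribute $O(\epsilon\ln\frac1\epsilon)$. So every weak limit of the measures with masses $u_j/n$ at $a_j$ has the form $u\,\d\varphi$, where $u$ is a bounded solution of the integral equation. The solution is unique because $G$ is positive definite and $\nu>0$.\QED

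As $w\to\infty$ we have $w^2p_w\to\Im z$, so the usual NDR \eqref{ndr} is the leading order of the equations for $V_w$.

\begin{lemma}\label{tight}
The finite-gap states with $E\subset\{|z|<R\}$ satisfy $\E\sup_{|z|\ge10R}|\n(z)|\le C$, uniformly in $E$.
\end{lemma}
\Pf Let $w$ be real with $|w|\ge4R$. In $R<|z|<3R$ the function $V$ is harmonic and $O(R/w^2)$. So $\E\,\n(z)\cdot\n(w)=2i(z-w)^2\pa_zV$ is bounded by an absolute constant on $|z|=2R$, and hence for $|z|\ge2R$.

Expand $\n$ in Chebyshev polynomials of $y=4R/z\in[-1,1]$, with coefficients $\mathbf a_l\in\R^3$. The disk $|y|\le2$ contains the Bernstein ellipse of parameter $3$, so $|\E\,\mathbf a_l\cdot\n(w)|\le C3^{-l}$. Taking the $l$-th coefficient in $w$ gives $\E|\mathbf a_l|^2\le2C3^{-l}$. The expansion therefore converges in mean, uniformly on the ellipse of parameter $3/2$. This ellipse contains $|y|\le2/5$.\QED

\paragraph{Proof of Theorem \ref{thmA}.}
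By Lemma \ref{tight} and Montel's theorem, the finite-gap states are tight in $\X_{10R}$. They are factorized by Lemma \ref{null}. Invariance and \eqref{fact} pass to weak limits, and every limit has kernel $2i\pa_zV_w$ by Propositions \ref{limC} and \ref{limG}. By Theorem \ref{rigid} the limit is unique. The continuity of $\n\mapsto\psi$ gives the convergence and the invariance properties.

In case (C), $w^2V_w\to\Im z-g$ as $w\to\infty$, so $\E\,n^3(z)=\P'(z)$. Comparing \eqref{quasi} with \eqref{jets} gives $\E|\psi_\K|^2=2\I(\K)$.\QED

\paragraph{Proof of Theorem \ref{thmB}.}
Here $\P$ maps $\Omega$ conformally onto $\H$, so $V_w=-\Im\vartheta_w(\P)$ and the limiting kernel is \eqref{kernelP}. By Theorem \ref{rigid}, the limiting state is that of Corollary \ref{brown}. The function $M^{x,t}$ is the dressing of $M_T$ for the first pair in \eqref{pairs}. It is unique by Liouville's theorem and stationary by Proposition \ref{inv}. From $\T_\theta\n=\Ad\wt m\,\e_3$ we get $\n_1=\mathbf B\times\e_3$, that is, $\psi=\mathbf B^2+i\mathbf B^1$. Finally, $\wt m\,e^{-ix\P\sigma_3}$ solves \eqref{zs}. The coefficient of $z^{-1}$ in the $(1,1)$ entry of that equation is $\frac12\pa_x\mathbf B^3+T=\frac12|\psi|^2$.\QED

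\section{Mixing and the power spectrum of the bound state condensate}

Now $W=0$, $T=\frac12$, $\Sigma=[-1,1]$, $f_r(\zeta)=\sqrt{\zeta^2-2r}$ and $\P(z)=\sqrt{z^2+1}$. We write $M,f,h$ for $M_T,f_T,h_T$, and $\mathcal F_r$ for the Brownian filtration. Let $\mathcal A$ be the algebra of polynomials in the entries of $M$ at finitely many points of $\R\setminus\Sigma$. It consists of bounded functions and is dense in $L^2$ of the law of $M$.

We use two elementary formulas. Let $\lambda,\lambda'\in\R\setminus\Sigma$, and let $M(\lambda)\otimes M(\lambda')$ act on the product of two representations of spin $s$. The generator of \eqref{sde} is a combination of Casimir operators. Hence the conditional expectation given $\mathcal F_{r_0}$ is $M_{r_0}(\lambda)\otimes M_{r_0}(\lambda')$, followed by multiplication of the component of spin $j$ by
\begin{equation}\label{casimir}
\exp\left(-\frac12\int_{r_0}^{1/2}\left[s(s+1)\Big(\frac1{f_r(\lambda)}-\frac1{f_r(\lambda')}\Big)^2+\frac{j(j+1)}{f_r(\lambda)f_r(\lambda')}\right]\d r\right).
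\end{equation}
Also, for $\Re a>0$ and $\Re b>0$,
\begin{equation}\label{integral}
\frac12\int_0^\infty\Big(\frac1{\sqrt{a^2+u}}-\frac1{\sqrt{b^2+u}}\Big)^2\d u=\ln\frac{(a+b)^2}{4ab}.
\end{equation}

\subsection{The rotation of the noise}

Let $\mathcal H$ be the space of square integrable $\C^3$-valued functions $\Theta(M)$. For $\vartheta$ real and analytic near $\Sigma$, dress by $\gamma=e^{\vartheta\hat\e_3}$ and set
\[
(U_\vartheta\Theta)(M)=\Ad h(0)^{-1}\,\Theta(\wt M).
\]
By Proposition \ref{inv} these operators are unitary, and $U_{\vartheta+\vartheta'}=U_\vartheta U_{\vartheta'}$. They are strongly continuous in $\vartheta$ for uniform convergence near $\Sigma$.

\begin{lemma}\label{conf}
Let $\chi$ be real, odd, analytic and sufficiently close to the identity on $|\zeta|\le10$, with $\chi(1)=1$. Then there is an isometry $Z$ of $\mathcal H$ with $ZU_\vartheta=U_{\vartheta\circ\chi}Z$ for all $\vartheta$.
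\end{lemma}
\Pf Write $\chi(\zeta)^2=\phi(\zeta^2)$, and put $2\tilde r=\phi(2r)$ and $\chi_r(z)=\sqrt{\phi(z^2+2r)-\phi(2r)}$. Then $\chi_r$ is odd and univalent in $|z|<5$, and
\[
\chi_r\circ f_r=f_{\tilde r}\circ\chi,\qquad \chi_r'(0)^2=\d\tilde r/\d r .
\]
Factorizing in the variable $\chi_r(z)$, define $h_r$ and $\wt M_r$ by $\wt M_r(\chi(\zeta))=h_r(f_r(\zeta))M_r(\zeta)$ on $|\zeta|=2$. Formula \eqref{key} still holds, and we apply Liouville's theorem in the variable $\chi_r(z)$. Since $\chi_r'(0)/\chi_r(z)=1/z+O(z)$, the martingale part of $\delta h(0)$ is as before, and the drift cancels again. Thus $\delta\wt M=\chi_r'(0)\,\d\wt B/f_{\tilde r}$, which is \eqref{sde} in the time $\tilde r$. At $r=\frac12$ we have $\tilde r=\frac12$, so $(Z\Theta)(M)=\Ad h(0)^{-1}\Theta(\wt M)$ is an isometry.

Extend each $\Theta$ by the rule $\Theta((h\circ f)M)=\Ad h(0)\,\Theta(M)$, for unitary $h$ analytic near $[-i,i]$. Then $U_\vartheta\Theta(g)=\Theta(ge^{-\vartheta\hat\e_3})$ and $Z\Theta(g)=\Theta(g\circ\chi^{-1})$. The intertwining relation follows.\QED

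\begin{proposition}\label{nofix}
Neither of the groups $(U_{s\zeta})_{s\in\R}$ and $(U_{s\zeta^2})_{s\in\R}$ has a nonzero fixed vector.
\end{proposition}
\Pf Suppose that $(U_{s\zeta^p})$ has one, where $p\in\{1,2\}$.

{\it Step 1: a vector fixed by all flows of one parity.} Let $a_l$ be the self-adjoint generator of $U_{s\zeta^{p+2l}}$, $l\ge0$. By the spectral theorem we regard the $a_l$ as functions on one probability space. Choose $c_l>0$ so small that $\sum c_l|a_l|<\infty$ almost everywhere, and that for all $\epsilon_l\in[0,1]$ the function
\[
\vartheta=\zeta^p+\sum_{l\ge1}\epsilon_lc_l\zeta^{p+2l}
\]
is a multiple of $\chi^p$ with $\chi$ as in Lemma \ref{conf}. By that lemma, the generator $a_0+\sum\epsilon_lc_la_l$ of $U_{s\vartheta}$ has a nonzero kernel. At a point where some $a_l$ is nonzero, this sum is nonzero for almost every $\epsilon$. By Fubini's theorem, for almost every $\epsilon$ the kernel equals $\bigcap_l\ker a_l$. So some $\Theta_0\ne0$ lies in this intersection.

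{\it Step 2: weak limits at the foot of the segment.} We claim that, as $w\downarrow0$, weakly in $L^2$,
\begin{equation}\label{weak}
n^a(w)\,n^b(2w)\rightharpoonup\tfrac8{27}\,\delta^{ab},\qquad n^a(-w)\,n^b(2w)\rightharpoonup0 .
\end{equation}
These variables are bounded, so it suffices to condition on $\mathcal F_{r_0}$ with $r_0<\frac12$. Use \eqref{casimir} with $s=1$, noting that $f_r(\P(\pm w))=\pm\sqrt{w^2+1-2r}$. The integral of $|f_r(\lambda)f_r(\lambda')|^{-1}$ diverges as $w\to0$. For points of opposite sign the bracket in \eqref{casimir} is at least $2|f_r(\lambda)f_r(\lambda')|^{-1}$, so all components tend to zero. For points of equal sign the components with $j=1,2$ tend to zero, and by \eqref{integral} the factor for $j=0$ tends to $\frac89$. At time $r_0$ the dot product of the two vectors tends to $1$, because $M_{r_0}$ is analytic at $\zeta=1$. This proves \eqref{weak}.

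{\it Step 3: contradiction.} Let $\mathcal L_w=\frac{\d}{\d s}U_{s\vartheta_w}|_{s=0}$, with $\vartheta_w$ from \eqref{pairs}. Formulas \eqref{lax}, \eqref{Dw} and \eqref{bloch} hold for every real $w\ne0$, with the circle replaced by a curve closely surrounding $[-i,i]$. Hence
\[
\mathcal L_w\Theta=D_w\Theta+w^{-1}\,\n(w)\times\Theta .
\]
Take $\Theta=F\,\mathbf a\times\n(2w)$, with $F\in\mathcal A$ and $\mathbf a\in\R^3$. By \eqref{dress}, $D_{\pm w}F$ stays bounded as $w\to0$. So \eqref{weak} gives
\[
w\mathcal L_w\Theta=F\,\mathbf a\times(\n(w)\times\n(2w))+F\,\n(w)\times(\mathbf a\times\n(2w))+O(w)\ \rightharpoonup\ \tfrac{16}{27}F\mathbf a ,
\]
and in the same way $w\mathcal L_{-w}\Theta\rightharpoonup0$.

The function $\vartheta_w+\vartheta_{-w}$ is odd, and $\vartheta_w-\vartheta_{-w}$ is even with value $O(w)$ at $0$. Their Taylor series converge near $\Sigma$. By Step 1, $\Theta_0$ is orthogonal to $(\mathcal L_w+\mathcal L_{-w})\Theta$ if $p=1$. If $p=2$, it is orthogonal to $(\mathcal L_w-\mathcal L_{-w})\Theta+O(w)$, where the error comes from the constant term. In both cases, multiplying by $w$ and letting $w\to0$ gives $\Theta_0\perp F\mathbf a$. These vectors span a dense subspace, so $\Theta_0=0$.\QED

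\subsection{Proof of Theorem \ref{thmC}}

\paragraph{Mixing.}
Let $F,F'\in\mathcal A$. We may assume that $F$ is an eigenfunction of dressing by constant diagonal matrices. Then the constant term of $\vartheta$ in \eqref{pairs} contributes only a phase, and we drop it.

The martingale $\E[F|\mathcal F_r]$ is a polynomial in values of $M_r$. Its differential is $\Theta^F_r(M_r)\cdot\d B_r$, where $\Theta_r^F$ is a polynomial with coefficients continuous in $r$. By Proposition \ref{inv} and It\^o's isometry,
\[
\mathrm{Cov}\big(F(\wt M),F'(M)\big)=\int_0^{1/2}\E\Big[\Theta^F_r(\wt M_r)\cdot\Ad h_r(0)\,\overline{\Theta^{F'}_r(M_r)}\Big]\d r .
\]
With $\rho=\sqrt{2r}$, Brownian scaling shows that $M_r(\rho\,\cdot)$ has the law of $M$. The covariance therefore equals
\begin{equation}\label{cov}
\int_0^1\big\langle U_{2\rho x\zeta+4\rho^2t\zeta^2}\,\Theta_\rho,\Theta'_\rho\big\rangle\,\rho\,\d\rho ,
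\end{equation}
where $\Theta_\rho,\Theta'_\rho\in\mathcal H$ are bounded, continuous in $\rho>0$, and independent of $(x,t)$. Approximating them by step functions reduces \eqref{cov} to terms
\[
\iint\Big(\int_{\rho_1}^{\rho_2}e^{i(\rho xq+\rho^2t\omega)}\rho\,\d\rho\Big)\d\mu(q,\omega),
\]
where $\mu$ is a joint spectral measure of the two groups. By Proposition \ref{nofix}, $\mu$ does not charge $\{q\omega=0\}$. Off this set the inner integral tends to zero as $|x|+|t|\to\infty$, by van der Corput's lemma. So the flow $M\mapsto M^{x,t}$ is mixing, and (i) follows because $\psi$ is a function of $M$.

By Theorem \ref{thmB}, the integral in (ii) is $\mathbf B^3(\ell,t)-\mathbf B^3(0,t)$. The two terms are Gaussian with variance $\frac12$, and they are asymptotically independent by mixing. This proves (ii).

\paragraph{Absolute continuity.}
We have $\psi(0,0)=\sqrt2\,\e\cdot B_T$ with $\e=(i,1,0)/\sqrt2$. Let $\mu$ now be the spectral measure of the constant vector $\e\in\mathcal H$ for the group $U_{2x\zeta}$. As in \eqref{cov},
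\[
\E\,\psi(x,0)\overline{\psi(0,0)}=\int_0^12\rho\,\d\rho\int e^{i\rho xq}\,\d\mu(q).
\]
Thus the power spectrum is the law of a product $\rho q$ of independent variables, where $\rho\in[0,1]$ has a density and $q$ has law $\mu$. Since $\mu(\{0\})=0$, this law has a density $S$. Moreover $\int_{-k}^kS\ge N(k)$, where $N(k)=\mu([-k,k])$. It remains to show that $N(k)$ is not $o(\sqrt k)$. For this we need a diffusive bound on the transfer matrix $\Phi(x;z)$ at $t=0$.

\begin{lemma}\label{diff}
For real $x$ and $w$, $\E\|\Phi(x;w)-\Phi(x;0)\|^2\le Cw^2|x|$.
\end{lemma}
\Pf For real $z$ the matrix $\Phi$ is unitary and $\|\pa_z\Phi\|\le|x|$. So we may assume $|x|\ge4$ and $|w|\le\varrho/2$, where $\varrho=|x|^{-1/2}$.

Let $z=\varrho e^{i\alpha}$. It\^o's formula shows that $\ln|m(z)v_a|^2$ is Gaussian, with mean and variance both equal to
\[
\int_0^{1/2}\Big(\Im\frac1{\sqrt{z^2+1-2r}}\Big)^2\d r\le\frac12\ln\frac1{|\cos\alpha|},
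\]
where we used \eqref{integral}. The same holds for $\wt m$. Also $|x\,\Im\P(z)|\le C$. By \eqref{bloch}, the variable $Y=\int_0^\pi\ln\|\Phi(x;\varrho e^{i\alpha})\|\,\d\alpha$ therefore satisfies $\E Y^2\le C$.

The function $\ln\|\Phi\|$ is nonnegative, subharmonic, and zero on $\R$. The Poisson formula in the half-disk gives $\ln\|\Phi(x;u+iy)\|\le CYy/\varrho$ for $|u|\le\varrho/2$ and small $y>0$. Since $i\Phi^{-1}\pa_z\Phi$ is Hermitian and traceless on $\R$, the left side is $y\|\pa_z\Phi(x;u)\|+O(y^2)$. Hence $\|\pa_z\Phi(x;u)\|\le CY|x|^{1/2}$, and we integrate in $u$.\QED

\paragraph{The singularity at zero wavenumber.}
Identify $\C^3$ with $\mathrm{Sym}^2\C^2$ isometrically and equivariantly. Then $v_1\otimes v_1$ is a unimodular multiple of $\e$ or of $\bar\e$. These two vectors have the same function $N$, because $U_\vartheta$ commutes with complex conjugation. For $w>0$ and $\lambda=\P(w)$ put
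\[
\Theta_w=\mathrm{Sym}\big(M(\lambda)v_1\otimes M(-\lambda)v_1\big),\qquad\|\Theta_w\|\le1 .
\]
Formula \eqref{casimir} with $s=\frac12$, $j=1$ and $r_0=0$ gives
\[
\langle\Theta_w,v_1\otimes v_1\rangle=\exp\Big(-\frac12\int_0^{1/2}\frac{\d r}{\lambda^2-2r}\Big)=\Big(\frac w\lambda\Big)^{1/2}.
\]
Under the $x$-flow, $\wt M(\pm\lambda)v_1=e^{\pm ix\lambda}\Phi(x;\pm w)M(\pm\lambda)v_1$. The two phases cancel in $\Theta_w$, so Lemma \ref{diff} gives $\|U_{2x\zeta}\Theta_w-\Theta_w\|^2\le Cw^2|x|$. Averaging over $0\le x\le1/k$, we see that the spectral projection of $\Theta_w$ onto $\{|q|>k\}$ has norm at most $Cw/\sqrt k$. Split the scalar product above into the ranges $|q|\le w^2$ and $2^jw^2<|q|\le2^{j+1}w^2$. The Cauchy--Schwarz inequality yields
\[
(w/\lambda)^{1/2}\le N(w^2)^{1/2}+C\sum_{j\ge0}2^{-j/2}N(2^{j+1}w^2)^{1/2}.
\]
If $N(k)$ were $o(\sqrt k)$, the right side would be $o(w^{1/2})$ by dominated convergence. This is impossible because $\lambda\to1$, and (iii) is proved.\QED

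\appendix
\section{Factorization of unitary loops}

The following is the vanishing lemma of \cite{Zhou} in the form that we need.

\begin{lemma}\label{birk}
Let $\Gamma$ be a smooth Jordan curve symmetric about $\R$, and let $g$ be unitary and analytic near $\Gamma$. Then $g=g_+^{-1}g_-$ in a unique way, with $g_+$ analytic and invertible inside $\Gamma$, $g_-$ analytic and invertible outside, and $g_-(\infty)=\1$. Both factors are unitary. The factorization extends to a smooth map on an open neighbourhood of $g$ in the space of matrix functions of class $H^1(\Gamma)$.
\end{lemma}
\Pf By Birkhoff's theorem \cite{CG}, $g$ factorizes with partial indices $(k,-k)$. The loops with zero indices form an open set, on which the normalized factors are unique and depend analytically on the loop. If $k\ne0$, there are nonzero row vectors $y_+$, analytic inside, and $y_-$, analytic outside and vanishing at infinity, with $y_+g=y_-$. By unitarity, the functions $y_\pm(z)y_\pm(\bar z)^*$ agree on $\Gamma$. They form an entire function that vanishes at infinity, hence identically. On $\R$ outside $\Gamma$ this function is $|y_-|^2$, so $y_-=0$, a contradiction. The factors have determinant one by Liouville's theorem, and they are unitary by uniqueness.\QED

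\end{document}
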